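# Interactive Coding for Insertions and Deletions: Reaching the Singleton Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines the trade-off between rate and noise for **interactive communication over large-alphabet insertion-deletion channels**.

- For every $\delta<1/4$ and $\varepsilon>0$ we give a coding scheme of **rate $1-4\delta-\varepsilon$** that tolerates a $\delta$ fraction of adversarial edit corruptions. Its alphabet size does not depend on the length of the protocol.
- **No scheme has rate above $1-4\delta$**, even against substitutions alone. To our knowledge, the optimal rate was not known for any $0<\delta<1/4$ in either error model.
- The scheme runs in **polynomial time**, given public random tables that are sampled once. This also gives the first efficient scheme with the **optimal error resilience** $1/4-\varepsilon$ for insertions and deletions.
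- The main tool is a two-dimensional relative of synchronization strings. It lets a receiver read the sender's clock and a counter from almost every uncorrupted symbol, **however many other symbols are corrupted**.

For binary channels we give a second scheme, of **rate $1-O(\sqrt\delta)$**. The best earlier rate for insertions and deletions was $1-O(\sqrt{\delta\log(1/\delta)})$.

## 1 Introduction

For one-way communication over large alphabets, synchronization errors are no more expensive than ordinary errors. Haeupler and Shahrasbi [HS17] showed this by using synchronization strings to build insertion-deletion codes that approach the Singleton bound.

Much less is known for interactive communication. There, one wrong symbol can make the rest of a conversation useless, and one deletion can leave the parties disagreeing about the time. Synchronization strings help through *channel simulations* [HSV18, HS18], which turn an insertion-deletion channel into a substitution channel. A simulation multiplies the number of errors by a constant, and the scheme running on top of it loses further constants. The resulting schemes are efficient, but their rate and resilience are not optimal.

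There is a natural target. In an alternating scheme with $N$ rounds, Alice speaks $N/2$ times, and the adversary may spend all $\delta N$ errors on her symbols. The Singleton bound then leaves her $N/2-2\delta N$ useful symbols. This limits the rate to $1-4\delta$, even if the parties only want to exchange two fixed messages.

We show that this is the only obstruction. Every interactive protocol over a large alphabet can be protected against insertions and deletions at the rate at which two fixed messages can be protected against substitutions.

## 2 Our Results, Organization, and Related Work

### 2.1 The Singleton Bound for Interactive Communication

A scheme that simulates $n$ rounds over an alphabet $\Sigma$ by $N$ transmissions over an alphabet $\Gamma$ has rate $\frac{n\log|\Sigma|}{N\log|\Gamma|}$. Section 3 defines the channel, and Section 5 proves our main theorem.

**Theorem 2.1.** *For every $0<\varepsilon<1$ and every alphabet $\Sigma$ there is an alphabet $\Gamma$ with*
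$$\log|\Gamma|=\log|\Sigma|+O(\varepsilon^{-3}+\log\log|\Sigma|)$$
*such that, for all large $N$, there is a randomized scheme of length $N$ over $\Gamma$ with the following property. For every $\delta$, it simulates every protocol over $\Sigma$ with $n\le(1-4\delta-\varepsilon)N$ rounds against $\delta N$ edit corruptions, with failure probability $2^{-\Omega(\varepsilon N)}$.*

*The scheme runs in polynomial time given tables of polynomial size. With probability $1-2^{-\Omega(N)}$, uniformly random tables work for all protocols, inputs and adversaries. The adversary may know the tables.*

Section 6 proves the matching bound.

**Theorem 2.2.** *If a scheme of length $N$ over $\Gamma$ simulates all $n$-round protocols over $\Sigma$ against $E$ substitutions with failure probability at most $1/3$, then*
$$n\log|\Sigma|\le\max\{N-4E,0\}\log|\Gamma|+2\log3 .$$

**Corollary 2.3.** *As $|\Sigma|\to\infty$, the best rate achievable against a $\delta$ fraction of edit corruptions tends to $\max\{1-4\delta,0\}$. The same holds for substitutions.*

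Schulman [Sch96] gave the first constant-rate scheme against adversarial substitutions. Braverman and Rao [BR14] reached the optimal resilience $1/4-\varepsilon$, and Ghaffari and Haeupler [GH14] did so efficiently. These works do not determine the optimal rate.

The study of rates at low noise began with Kol and Raz [KR13]. Haeupler [Hae14] conjectured that a loss of order $\sqrt\delta$ is unavoidable when $\Gamma=\Sigma$. Theorem 2.1 does not conflict with this. As in the large-alphabet simulations of [HSV18, HS18], our $\Gamma$ is slightly larger than $\Sigma$.

### 2.2 Efficient Coding with Optimal Resilience

Braverman, Gelles, Mao and Ostrovsky [BGMO17] introduced interactive coding for insertions and deletions. Sherstov and Wu [SW19] reached the optimal resilience with a deterministic scheme of small constant rate and exponential running time. The polynomial-time scheme of [HSV18] tolerates a $1/44-\varepsilon$ fraction of errors. The near-linear-time scheme of [HS18, Theorem 8.2] tolerates a sufficiently small constant fraction.

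Taking $\Sigma=\{0,1\}$ in Theorem 2.1 gives the following.

**Corollary 2.4.** *Every $n$-round binary protocol can be simulated against a $1/4-\varepsilon$ fraction of edit corruptions with $O(n/\varepsilon)$ symbols from an alphabet of size $O_\varepsilon(1)$. Given the tables, the running time is polynomial.*

Our tables are not explicit, our schemes use private coins, and we do not claim near-linear time.

### 2.3 Techniques

We do not simulate a substitution channel. Each party keeps a stack and changes it by one move per received symbol. This is a two-sided form of the *rubber method* for channels with feedback [ADL06], and rewinding under feedback is also used in [EGH16].

We have no feedback. Instead, Section 4 shows how almost every uncorrupted symbol can reveal the height of the sender's stack. The streaming decoders of [HS17] do not suffice for this, because their error bounds allow further misdecodings for every insertion. Our counting argument is in the spirit of potent tree codes [GMS14] and list tree codes [BE17].

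A potential function then shows that every error costs at most four rounds.

### 2.4 Binary Channels

Section 7 treats the case $\Gamma=\Sigma=\{0,1\}$.

**Theorem 2.5.** *For all small $\delta$ there is a private-coin scheme over the binary channel that has rate $1-O(\sqrt\delta)$, tolerates a $\delta$ fraction of edit corruptions, and fails with probability $2^{-\Omega_\delta(N)}$.*

The binary channel simulations of [HSV18, HS18] lose $\Theta(\sqrt{\delta\log(1/\delta)})$ in rate, and so does the coding scheme of [HSV18]. Theorem 2.5 reaches, for adversarial insertions and deletions, the order that [Hae14] conjectures to be optimal for random bit flips. We claim neither efficiency nor a converse for this theorem.

## 3 Definitions and Preliminaries

Logarithms are binary. We write $q[1,i]$ for the length-$i$ prefix of a string $q$, which is empty if $i\le0$. The edit distance $ED$ counts insertions and deletions.

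**Protocols.** In a protocol the parties alternate, starting with Alice, and send one symbol per round. We extend each protocol indefinitely by dummy rounds. For given inputs, $z$ denotes the noiseless transcript.

A string is *consistent* for a party if each symbol in that party's positions is the one it would send after the preceding prefix. A common prefix of a string consistent for Alice and a string consistent for Bob is a prefix of $z$.

**The channel.** We use the edit corruptions of [BGMO17]. Alice transmits first. Afterwards, a party transmits one symbol whenever it receives one. The adversary may deliver a transmitted symbol unchanged. At the cost of one error, she may instead delete it and insert any symbol, addressed to either party. We call the error a *substitution* if the new symbol goes to the intended receiver, and a *bounce* if it goes back to the sender.

The adversary knows the inputs and all symbols transmitted so far, but not the private coins.

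A scheme of even length $N$ ends when a party is about to transmit for the $(N/2+1)$-st time. Both parties must then output $z[1,n]$. A $\delta$ fraction of errors means at most $\delta N$ errors. If there are $B$ bounces, the two parties' numbers of transmissions differ by at most $B+1$. So the total number $t$ of transmissions satisfies
$$N-B-1\le t\le N. \tag{1}$$

**Fingerprints.** We use two-stage hashing, as in [Hae14]. Encode the objects to be compared injectively as binary vectors of a common length. Given a public binary matrix $M$ with $\Lambda$ rows and a fresh private element $\alpha$ of a field $\mathbb F$, view $Mx$ as the coefficient vector of a polynomial. The *fingerprint* of $x$ is $\alpha$ together with the value of this polynomial at $\alpha$.

A *comparison* tests up to three pairs of objects for equality, using one $\alpha$ and a matrix that no other comparison uses. A *false match* is a pair of distinct objects with equal fingerprints.

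**Lemma 3.1.** *Suppose that an execution makes at most $N$ comparisons, and that the objects in each are fixed before its $\alpha$ is drawn. Suppose also that the list of compared objects and matrix indices always belongs to a set of $2^{\beta N}$ lists that does not depend on the matrices, where $\beta\ge1$.*

*For $0<\gamma<1$ there are fingerprints of $O(\log(2\beta/\gamma))$ bits for which random matrices have the following property with probability at least $1-2^{-N}$. Against every adversary, at most $3\gamma N$ comparisons contain a false match, except with probability $2^{-\Omega(\gamma N)}$.*

*Proof.* Take $\Lambda=\lceil(\beta+4)/\gamma\rceil+2$ and $|\mathbb F|=\Theta(\Lambda/\gamma)$ with $|\mathbb F|\ge3\Lambda/\gamma$.

Fix a list. Each comparison contains a pair $x\ne x'$ with $Mx=Mx'$ with probability at most $2^{2-\Lambda}$, independently of the others. The probability that $\gamma N$ comparisons do so is at most $2^N2^{(2-\Lambda)\gamma N}\le2^{-(\beta+3)N}$. A union bound covers all lists.

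In any other comparison, a false match has probability at most $3\Lambda/|\mathbb F|\le\gamma$ given the past. A Chernoff bound finishes the proof. ∎

## 4 Tracking a Counter Under Insertions and Deletions

A sender holds a counter $h_k\in\{0,\dots,2N\}$ at its steps $k=1,2,\dots$, where $k\le N$, $h_0=0$ and $|h_k-h_{k-1}|\le2$. At step $k$ it transmits a label $\lambda(k,h_k)$.

The receiver gets labels $r_1,r_2,\dots$, at most $N$ in all. Some of the transmitted labels appear among them, in order, and we call these *genuine*. The others are arbitrary. We assume no bound on the number of lost or inserted labels.

**Theorem 4.1.** *For every $0<\varepsilon<1$ there are a number $Q=2^{O(\varepsilon^{-3})}$ and a polynomial-time streaming decoder with the following property. With probability at least $1-2^{-N}$, a random labeling $\lambda$ with $Q$ labels is such that, in every execution, the decoder outputs $(k,h_k)$ upon receiving $\lambda(k,h_k)$ for all but $\varepsilon N$ of the genuine labels.*

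### 4.1 The Decoder

Let $K=\lceil5/\varepsilon\rceil$ and $Q=2^{34K^3}$. A *point* is a triple $(j,k,h)$, with *time* $j$ and *state* $(k,h)$. It is *supported* if $r_j$ has been received and equals $\lambda(k,h)$.

There is a *link* from $(j,k,h)$ to $(j',k',h')$ if
$$j<j',\qquad k<k',\qquad |h'-h|\le2(k'-k).$$
Its *length* is $(j'-j)+(k'-k)$.

The decoder grows a tree of *accepted* points from the root $(0,0,0)$. A state is *exhausted* once $K$ accepted points have it. After receiving $r_j$, the decoder repeatedly looks for a nonempty path of links such that:

- the path starts at an accepted point;
- its other points are supported, are not yet accepted, and have states that are not exhausted;
- its average link length is at most $K$.

It adds each path it finds to the tree. When no such path remains, it outputs the state of any accepted point with time $j$, or a default state if there is none.

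Each search is a longest-path computation in an acyclic graph on $O(N^3)$ points, with link weights $K-\text{length}$. So the decoder runs in polynomial time.

The states on a path are distinct, so no state occurs in more than $K$ accepted points. The average link length in the whole tree is at most $K$.

### 4.2 Analysis

The *excess* of a tree is its number of points minus the number of distinct times among them.

**Lemma 4.2.** *With probability at least $1-2^{-N}$ over $\lambda$, the excess is at most $N/K$ in every execution.*

*Proof.* Consider the first moment at which the excess is larger. Before the last path was added, the tree had at most $N+N/K$ non-root points, and a path adds at most $N$. So the tree has at most $3N$ links, of total length at most $3KN$.

We count such trees. There are at most $2\cdot4^{3N}$ ordered shapes and at most $2^{3KN}$ sequences of link lengths. A link of length $\ell\ge2$ leaving a given point can be chosen in at most $4\ell^2\le4^\ell$ ways. So there are at most $2^{16KN}$ trees.

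Fix one in which the excess is more than $N/K$ and no state occurs more than $K$ times. More than $N/K$ of its points share their time with another point. These points have more than $N/K^2$ distinct states.

If the tree is accepted, then points with equal times have equal labels. So each of these states must have the same label as another state. A graph on $v$ vertices with no isolated vertex has a forest with at least $v/2$ edges. The required equalities therefore have probability at most $Q^{-N/(2K^2)}=2^{-17KN}$. A union bound proves the lemma. ∎

*Proof of Theorem 4.1.* Fix a labeling as in Lemma 4.2. At most $2N$ non-root points are ever accepted, so at most $2N/K$ states are ever exhausted.

Each genuine label $r_j=\lambda(k,h_k)$ defines a supported point $(j,k,h_k)$. Discard those whose state is ever exhausted, which are at most $2N/K$. The remaining points and the root form a path $P$ of total length at most $2N$.

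Call a point $x$ of $P$ *late* if it is not accepted when the decoder produces its output for the time of $x$. Let $x'$ be the last point of $P$ before $x$ that is accepted at that moment. The subpath from $x'$ to $x$ meets the decoder's first two conditions. Its average link length must therefore exceed $K$.

Take this subpath for the last late point, and repeat for the last late point at or before its start. We obtain link-disjoint subpaths of $P$, each with average link length above $K$, such that every late point ends one of their links. Hence there are at most $2N/K$ late points.

A point of $P$ that is not late is decoded correctly, unless another accepted point has the same time. By Lemma 4.2 there are at most $N/K$ such times. In total, at most $5N/K\le\varepsilon N$ genuine labels are misdecoded. ∎

## 5 A Coding Scheme Approaching the Singleton Bound

### 5.1 The Scheme

Each party keeps a *stack*, which is a string consistent for that party. Its length is the party's *height*. Alice starts with her first protocol symbol, and Bob starts with the empty string. There are three moves.

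- **Push $y$:** append $y$, and then the party's own next protocol symbol.
- **Pop:** remove the last two symbols, if there are that many.
- **Stay:** do nothing.

Thus Alice's height is always odd and Bob's is always even.

Each party also keeps a *target*, which is its estimate of the other party's height. Alice's initial target is $0$. The tables consist of a labeling $\lambda$ and one fingerprint matrix for each party and each $k\le N$.

**Transmitting.** In its $k$-th transmission, a party with stack $q$, height $g$ and target $h^*$ sends:

- the label $\lambda(k,g)$;
- the data symbol $q[h^*+1]$, or an arbitrary symbol if $g\le h^*$;
- fingerprints of $h^*$, of $q[1,\min\{h^*-1,g\}]$, and of $q[1,\min\{h^*,g\}]$.

**Receiving.** A party with stack $v$ and height $h$ gives the received label to the decoder of Theorem 4.1 and obtains a pair $(k,g)$. It sets its target to $g$. Using the matrix of the other party's $k$-th transmission, it then applies the first rule that fits.

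1. If the first fingerprint does not match $h$, stay.
2. If $h\ge g+3$, or the second fingerprint does not match $v[1,\min\{h-1,g\}]$, pop.
3. If $g>h$ and the third fingerprint matches $v$, push the data symbol.
4. Otherwise, stay.

At the end, each party outputs the first $n$ symbols of its stack.

### 5.2 Clean Deliveries

A delivery is *clean* if it is uncorrupted, the decoder returns the sender's true state, and there is no false match. A transmitted symbol is *aimed* if the sender's target equals the true height of the intended receiver. Two facts follow from the rules.

- After a clean delivery, the receiver's reply is aimed.
- On a clean delivery of a symbol that is not aimed, the receiver stays.

For a party $P$, let $h_P$ be its height. Let $c_P$ be the length of the longest common prefix of its stack and $z$. Define its *value* by
$$u_P=c_P-(h_P-c_P).$$
Call $P$ *correct* if $c_P=h_P$.

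By consistency, the first wrong symbol of a stack lies in a position of the other party. So if $P$ is not correct, then $c_P\le h_P-2$, and a pop raises $u_P$ by $2$. Every move changes the value by $-2$, $0$ or $2$. Alice's value is odd and Bob's is even.

**Lemma 5.1.** *Let an aimed symbol from a sender $S$ be delivered cleanly to a receiver $R$.*

*(a) If $u_R<u_S$, then $u_R$ increases by $2$.*

*(b) If $u_R>u_S$, then this remains true after the move.*

*Proof.* Write $v,h$ for the stack and height of $R$, and $q,g$ for those of $S$. Rule 1 does not apply, and all fingerprint tests give the true answer.

Suppose first that $R$ is not correct. We claim that it pops, which gives both (a) and (b). If $h\ge g+3$, this is immediate. Otherwise $g\ge h-1$ by parity, so rule 2 compares the first $h-1\ge c_R+1$ symbols of $v$ and $q$. If these agreed, they would form a prefix of $z$, contrary to the definition of $c_R$. So $R$ pops.

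Now suppose that $R$ is correct, so that $u_R=h$.

In case (a) we have $h<u_S\le c_S\le g$. Hence $q[1,h+1]$ is a prefix of $z$. Rule 3 applies and pushes the right symbol.

In case (b), staying is harmless. If $R$ pushes, then $q[1,h]=z[1,h]$. Position $h+1$ belongs to $S$, so the pushed symbol is right and $u_R$ increases.

If $R$ pops, its new value is $h-2$, and there are two possible reasons for the pop.

- If $h\ge g+3$, then $h-2>g\ge u_S$.
- Otherwise $q$ differs from $z$ within the first $h-1$ symbols. Then $u_S<c_S\le h-2$.

In both cases the new value still exceeds $u_S$. ∎

### 5.3 The Potential

While a symbol from $S$ to $R$ is in transit, define
$$\Psi=\begin{cases}\min\{u_R+1,\ u_S\}&\text{if the symbol is aimed},\\ \min\{u_R-1,\ u_S\}&\text{otherwise}.\end{cases}$$
After the last delivery, we use the symbol that would be transmitted next. Initially $\Psi=1$.

**Lemma 5.2.** *A clean delivery increases $\Psi$ by $1$. A bounce decreases $\Psi$ by at most $2$. Any other delivery decreases $\Psi$ by at most $3$.*

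*Proof.* Primes denote values after the delivery. After a clean delivery the roles are exchanged and the reply is aimed, so
$$\Psi'=\min\{u_S+1,\ u_R'\}.$$
There are three cases.

- The symbol is not aimed. Then $u_R'=u_R$, so $\Psi'=\Psi+1$.
- It is aimed and $u_R<u_S$. Then $\Psi=u_R+1$, and Lemma 5.1(a) gives $\Psi'=u_R+2$.
- It is aimed and $u_R>u_S$. Then $\Psi=u_S$, and Lemma 5.1(b) gives $\Psi'=u_S+1$.

For the remaining claims we use $\Psi\le\min\{u_R+1,u_S\}$.

After a bounce, $S$ makes some move and transmits again. Hence
$$\Psi'\ge\min\{u_R-1,\ u_S-2\}\ge\Psi-2.$$

After any other delivery, $R$ makes some move and becomes the sender. Hence
$$\Psi'\ge\min\{u_S-1,\ u_R-2\}\ge\Psi-3.\qquad∎$$

*Proof of Theorem 2.1.* Choose $\lambda$ by Theorem 4.1 with parameter $\varepsilon/40$.

Each transmission defines one comparison. Its three fingerprinted objects are compared with the corresponding objects of the intended receiver, computed with the sender's true height. These objects are fixed before $\alpha$ is drawn.

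All stacks, targets and compared objects are determined by recording, for each delivery, the receiving party, the received label, and the move with any symbols it appends. There are $2^{\beta N}$ such records with $\beta=O(\log(Q|\Sigma|))$, over all protocols and inputs together.

Apply Lemma 3.1 with $\gamma=\varepsilon/40$. The fingerprints have $O(\log(2/\varepsilon)+\log\log|\Sigma|)$ bits, which gives the stated size of $\Gamma$.

Let $F$ be the number of uncorrupted deliveries that are not clean. The two decoders contribute at most $2\varepsilon N/40$ to $F$. Except with probability $2^{-\Omega(\varepsilon N)}$, false matches contribute at most $3\varepsilon N/40$. So $F\le\varepsilon N/8$.

Suppose that there are $A$ substitutions and $B$ bounces, with $A+B\le\delta N$. By Lemma 5.2 and (1), at the end
$$\Psi-1\ \ge\ t-4(A+F)-3B\ \ge\ N-4(A+B)-4F-1\ \ge\ (1-4\delta-\varepsilon)N.$$
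Both parties satisfy $c_P\ge u_P\ge\Psi-1\ge n$, so both output $z[1,n]$. All computations take polynomial time. ∎

## 6 The Singleton Bound

The converse uses the standard wait-and-push attack; compare [DJL13] and the resilience bound of [BR14].

*Proof of Theorem 2.2.* Consider the protocol in which each party sends its input, a uniformly random string of $n/2$ symbols. Let $X$ be Alice's input. With substitutions only, she speaks $N/2$ times.

The adversary passes Alice's first $m=\max\{N/2-2E,0\}$ symbols unchanged. She then samples a second Alice, with input $X'$ and her own coins, from Alice's conditional distribution given the transcript. Conditioned on the transcript, the two copies of Alice and Bob are independent.

Both copies hear all of Bob's later symbols. The adversary splits Alice's remaining rounds into two parts of at most $E$ rounds each. She picks one part at random, and in it she delivers the second Alice's symbols instead of the first's. This costs at most $E$ substitutions.

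The joint distribution of Bob's output and the pair $(X,X')$ is unchanged by exchanging $X$ and $X'$. So Bob recovers $X$ with probability at most $(1+\Pr[X=X'])/2$. A success probability of $2/3$ forces $\Pr[X=X']\ge1/3$.

On the other hand, $X'$ is a guess of $X$ made from the transcript. Once Bob's input and coins are fixed, that transcript is determined by $m$ symbols of Alice. Hence
$$\Pr[X=X']\le|\Gamma|^m\,|\Sigma|^{-n/2}.$$
Taking logarithms proves the theorem. ∎

The proof also applies with public randomness. It applies to any other fixed speaking order as well, since some party speaks at most $N/2$ times. Together with Theorem 2.1, it proves Corollary 2.3.

## 7 Interactive Coding over Binary Channels

A binary symbol has no room for labels or fingerprints. To prove Theorem 2.5 we must detect errors quickly while spending only $O(1)$ bits per $\delta^{-1/2}$ rounds. We do this by placing a hash value in the *position* of a random test bit. Positions are measured from an anchor found in the data, an idea borrowed from content-defined chunking [Man94].

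Let $E\le\delta N$ be the number of errors. Set
$$D=\lceil\delta^{-1/2}\rceil,\qquad G=\lceil\log D\rceil,\qquad L=GD.$$
Let $w$ be a multiple of $16$ close to $C\log D$, for a large constant $C$. A *word* consists of $2w$ bits.

For Alice, a *pair* is a sent bit and the next received bit. For Bob, it is a received bit and his reply. Each party measures time in its own pairs. Away from errors, both see the same pairs. An error changes the offset between their clocks by at most $1$, and contributes $O(1)$ to the edit distance between what they see.

We use two known results.

- **Tree codes** [Sch96]. For every arity $d$ and every depth, the edges of the $d$-ary tree can be labeled with $d^{O(1)}$ symbols so that any two root paths of equal length differ in at least half of their labels from the point where they separate.
- **Streaming indexing** [HS18, Lemma 6.1]. There are synchronization strings of any length over a fixed alphabet, with a streaming decoder, such that after $E'$ insertions and deletions all but $O(E')$ surviving symbols are assigned their correct index.

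### 7.1 Hashing a Run

A *block* is a sequence of $D$ pairs. For a sequence $x$ of blocks, $x_{(a,b]}$ denotes blocks $a+1,\dots,b$, and $x_{\le b}=x_{(0,b]}$.

**Lemma 7.1.** *There is a function $f$ from sequences of at most $G$ blocks to $[D^2]$ with the following property. Let $0=b_0<b_1<\dots<b_r\le G$. If $x_{\le b_i}\ne y_{\le b_i}$ and $f(x_{\le b_i})=f(y_{\le b_i})$ for all $i\ge1$, then*
$$r\le1+\sum_{i=1}^rED\bigl(x_{(b_{i-1},b_i]},\,y_{(b_{i-1},b_i]}\bigr).$$

*Proof.* Let $Z=D^2$. We define $f$ and symmetric weights $W_b,V_b$ on pairs of $b$-block sequences by induction. Put $V_0=1$ and
$$W_b(x,y)=\sum_{a<b}V_a(x_{\le a},y_{\le a})\,Z^{-ED(x_{(a,b]},\,y_{(a,b]})}.$$
Choose $f$ on $b$-block sequences to minimize the total $W_b$-weight of the pairs $x\ne y$ with $f(x)=f(y)$. Set $V_b=Z\,W_b$ on those pairs, and $V_b=0$ elsewhere.

Changing one value of $f$ cannot lower the total weight, as in Lovász's partition argument [Lov66]. So for every $x$,
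$$\sum_yV_b(x,y)\le\sum_yW_b(x,y).$$

At most $(8L)^e$ sequences of the same length lie at edit distance $e$ from a given sequence of at most $L$ pairs. Also $Z\ge16L$ for small $\delta$. So $m_b=\max_x\sum_yV_b(x,y)$ satisfies $m_b\le2\sum_{a<b}m_a$, which gives $m_b\le3^G\le Z$.

Under the hypothesis, $V_{b_r}(x_{\le b_r},y_{\le b_r})\ge Z^{\,r-\sum_iED(\cdot,\cdot)}$. Comparing the two bounds proves the lemma. ∎

### 7.2 Runs

Each party holds a consistent transcript $T$, which it extends in *runs* of at most $G$ blocks. During a run, every sent bit is masked by a bit of a *pad*, and every received bit is unmasked likewise. Pad bits are indexed by direction and by the party's own clock. The party's *view* is its sequence of masked pairs in the run.

In block $b$, the party acts as follows.

1. The *anchor* is the first position $a\le\sqrt D$ at which the last $s=\lfloor(\log D)/8\rfloor$ pairs of this block's view are all $(0,0)$.
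2. The party's *identifier* consists of $a$ and the $f$-value of its view of the previous blocks. It writes this injectively as three digits in $[m]$, where $m=\lfloor D/4\rfloor$.
3. The $3m$ pairs after the anchor form three segments. In segment $i$, at the position given by digit $i$, the party sends a fresh private bit and records the bit it receives.
4. In the three pairs after the segments, it repeats its three fresh bits. It compares the bits it receives with those it recorded.
5. Every other pair simulates two more rounds of the protocol and is appended to $T$.

The party stops the run as soon as one of the following happens.

- The anchor does not exist, or $a\le w$.
- A comparison in step 4 fails.
- Among the last $w$ pairs of its view (all of them, if there are fewer), either coordinate contains more than $3w/4$ ones.
- Block $G$ ends.

On stopping, it truncates $T$ to a whole number of words.

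**Lemma 7.2.** *There is a list of $O(L)$ pads with the following property. For all inputs, all equal starting transcripts and all choices of the fresh bits, at least half of the pads let an error-free synchronized run complete $G$ blocks.*

*Proof.* With a uniformly random pad, the common view is uniformly random, and step 4 never fails. The run stops early with probability at most
$$G\Bigl(w4^{-s}+(1-4^{-s})^{\sqrt D/s-1}\Bigr)+2L\cdot2^{-\Omega(w)},$$
which tends to $0$ with $\delta$.

The run depends only on the pad, the fresh bits and the next $2L$ bits of $z$. As in Newman's sampling argument [New91], Hoeffding's inequality and a union bound over these $2^{O(L)}$ cases show that $O(L)$ random pads suffice. ∎

### 7.3 Cycles

Alice proceeds in *cycles*. In each cycle she sends, in order:

1. the string $0^w$;
2. a header;
3. the string $0^{2w}$, during which she reads an instruction from Bob;
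4. a run, if so instructed;
5. the string $1^{2w}$.

The header of cycle $k$ contains four items:

- the $k$-th symbol of a synchronization string;
- the next tree-code symbol for the sequence of changes in the length of her transcript $T_A$;
- a fingerprint of $T_A$ with $\gamma=D^{-3}$, using the $k$-th matrix;
- the index of a random pad from Lemma 7.2.

These take $O(\log D)$ bits. They are encoded in a code of length $O(w)$ and edit distance at least $w$ whose codewords have a zero in every second position. A greedy choice gives such a code.

Bob counts the ones among the last $w$ bits he received. When the count reaches $7w/8$, he stops whatever he is doing and becomes *armed*. When he is armed and the count falls to $w/2$, he is *triggered* and is no longer armed. He starts armed, as if he had received $1^w$. When he has nothing else to send, he sends ones.

After a trigger, Bob waits $w/2$ pairs and decodes a header. The streaming decoder assigns it an index. He writes its tree-code symbol into the array cell with that index, overwriting any old entry. He decodes the array up to that cell by minimum distance, which gives an estimate of $|T_A|$. He then decides as follows.

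- If $|T_A|\ne|T_B|$, the party with the longer transcript deletes one word.
- If the lengths agree but the fingerprint does not match $T_B$, both delete one word.
- Otherwise, both start a run.

He sends Alice her instruction as two bits, each repeated $w$ times. She decodes each by majority.

### 7.4 Analysis

For a cycle, let $j$ be the number of errors in it and in its predecessor. Call the cycle *light* if $j<\eta w$, for a small absolute constant $\eta$. The values $j$ sum to at most $2E$, so $O(E/w)$ cycles are not light.

**Lemma 7.3.** *In a light cycle, Bob is armed at the start and at the end. He is triggered exactly once, and is not armed again before Alice's closing ones. The header and the instruction are decoded correctly, and any run starts with a clock offset of $O(j)$. If $j=0$, the offset is zero.*

*Proof.* Consider the number of ones among Alice's last $w$ bits. It equals $w$ at the start of the cycle and falls by one per pair during $0^w$. It then stays at most $3w/4+1$ until the closing ones begin, and afterwards it rises monotonically to $w$.

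Bob's count differs from this number by $O(j)$. For small $\eta$, this gives the claims about arming, and it places his only trigger within $O(j)$ pairs of its error-free position. The header and the instruction therefore suffer $O(j)$ edits, which they tolerate. ∎

Call a cycle *good* if it is light, Bob finds the right $k$ and $|T_A|$, and there is no false match. Call it *bad* otherwise.

**Lemma 7.4.** *For suitable matrices, there are $O(E/w+N/D^3)$ bad cycles, except with probability $2^{-\Omega_\delta(N)}$.*

*Proof.* Consecutive triggers are $\Omega(w)$ receptions apart. Outside $O(w)$ of Alice's pairs around a cycle boundary, arming Bob requires $\Omega(w)$ errors during his last $w$ receptions. So any cycle contains $O(1+j/w)$ triggers. By Lemma 7.3, the sequence of decoded headers differs from the sent sequence by $O(E/w)$ insertions and deletions.

Call cell $k$ *spoiled* if header $k$ does not arrive with its correct index, or if anything else is ever written there. By streaming indexing, $O(E/w)$ cells are spoiled.

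If the tree code is misdecoded at index $k$, then at least a quarter of some interval of cells ending at $k$ is spoiled. Choosing disjoint such intervals from right to left shows that this happens for $O(E/w)$ indices.

Finally, in cycle $k$ we compare $T_A$ and $T_B$ as they stand when $\alpha$ is drawn. The two transcripts evolve by $O(N)$ single-bit operations in total. So Lemma 3.1 applies with $\beta=O(1)$, and gives $O(N/D^3)$ false matches. ∎

Consider a good cycle with a run. The transcripts are equal at its start. If $j=0$, the parties have the same view, append the same bits, and stop together.

If $j\ge1$, let $b^*$ be the first block in which their views differ or one of them stops. The earlier blocks are simulated identically. Once one party stops, it sends ones, so the other stops within $O(w)$ pairs.

It remains to bound the number of blocks after $b^*$. Call a block a *trial* if both parties find their anchors at the same moment without stopping, and their identifiers differ.

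**Lemma 7.5.** *In a good cycle with $j\ge1$, all but $O(j)$ of the blocks after $b^*$ that both parties complete are trials. Except with probability $2^{-\Omega(\delta N)}$, good cycles contain $O(\delta N)$ trials in total.*

*Proof.* All but $O(j)$ blocks are free of errors while either party is in them. Consider such a block $b>b^*$ that both complete.

The offset is $O(j)$, which is less than $w-s$. Both anchors lie beyond position $w$. So the first occurrence of $(0,0)^s$ seen by the party that started the block earlier lies inside the other party's block too. It is also the first occurrence there. Hence the anchors occur at the same moment.

If the offset is nonzero, the anchor positions differ, and so do the identifiers.

If the offset is zero, the identifiers differ unless $f$ collides on the two distinct views of the first $b-1$ blocks. Cut both views at the starts of all blocks in which this happens. The pieces have total edit distance $O(j)$, since the cuts are at offset zero. By Lemma 7.1 there are $O(j)$ such blocks. This proves the first claim.

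In a trial some digit differs. If the block is free of errors, the party with the smaller digit records its bit before the other party draws the corresponding fresh bit. So, given the past, with probability at least $1/2$ a trial either meets an error or ends the run.

At most $O(E)$ trials meet an error. At most $O(E)$ trials end a run, because trials occur only in cycles with $j\ge1$. A Chernoff bound gives the second claim. ∎

**Lemma 7.6.** *Except with probability $2^{-\Omega_\delta(N)}$, there are $O(N/L+\delta N)$ good cycles with a run.*

*Proof.* Call a cycle that starts with $T_A=T_B$ *promising* if its pad and fresh bits would let an error-free run complete $G$ blocks. By Lemma 7.2, this has probability at least $1/2$ given all earlier cycles.

A promising cycle is bad, or has $j\ge1$, or lasts at least $L$ pairs. So there are $O(N/L+\delta N)$ promising cycles. A Chernoff bound finishes the proof. ∎

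*Proof of Theorem 2.5.* Let $p$ be the length in bits of the longest common prefix of $T_A$ and $T_B$ that consists of whole words. By consistency, this is a prefix of $z$. For a large constant $C'$, set
$$\Phi=p-C'\bigl(|T_A|+|T_B|-2p\bigr).$$
Define the *loss* of a cycle as its number of transmissions minus its increase in $\Phi$. There are three kinds of cycles.

- **Good, without a run.** The cycle has $O(w+j)$ transmissions. It deletes at least one word, and only words outside the common prefix. For large $C'$ its loss is $O(j)$.
- **Good, with a run.** Each block spends six pairs on tests, and the rest of the cycle costs $O(w)$. If $j\ge1$, the blocks from $b^*$ on cost $O(D)$ each. By Lemma 7.5 the loss is $O(w+\#\text{blocks}+D(j+\#\text{trials}))$.
- **Bad, or unfinished at the end.** The cycle has $O(L+j)$ transmissions and changes $O(L+j)$ transcript bits. Its loss is $O(L+j)$.

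By Lemmas 7.4–7.6, the total loss is
$$O\Bigl(w\bigl(\tfrac NL+\delta N\bigr)+\tfrac ND+D\delta N+L\bigl(\tfrac{\delta N}w+\tfrac N{D^3}+1\bigr)\Bigr).$$
Since $L/w=\Theta(D)$ and $D=\Theta(\delta^{-1/2})$, this is $O(\sqrt\delta\,N)$ for large $N$.

By (1), at the end $p\ge\Phi\ge(1-O(\sqrt\delta))N$. So both parties hold a prefix of $z$ of this length. ∎

## References

- **[ADL06]** R. Ahlswede, C. Deppe, V. Lebedev. Non-binary error correcting codes with noiseless feedback, localized errors, or both. ISIT 2006.
- **[BE17]** M. Braverman, K. Efremenko. List and unique coding for interactive communication in the presence of adversarial noise. *SIAM J. Comput.*, 2017.
- **[BGMO17]** M. Braverman, R. Gelles, J. Mao, R. Ostrovsky. Coding for interactive communication correcting insertions and deletions. *IEEE Trans. Inf. Theory*, 2017.
- **[BR14]** M. Braverman, A. Rao. Toward coding for maximum errors in interactive communication. *IEEE Trans. Inf. Theory*, 2014.
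- **[DJL13]** B. K. Dey, S. Jaggi, M. Langberg. Codes against online adversaries: large alphabets. *IEEE Trans. Inf. Theory*, 2013.
- **[EGH16]** K. Efremenko, R. Gelles, B. Haeupler. Maximal noise in interactive communication over erasure channels and channels with feedback. *IEEE Trans. Inf. Theory*, 2016.
- **[GH14]** M. Ghaffari, B. Haeupler. Optimal error rates for interactive coding II: efficiency and list decoding. FOCS 2014.
- **[GMS14]** R. Gelles, A. Moitra, A. Sahai. Efficient coding for interactive communication. *IEEE Trans. Inf. Theory*, 2014.
- **[Hae14]** B. Haeupler. Interactive channel capacity revisited. FOCS 2014. arXiv:1408.1467.
- **[HS17]** B. Haeupler, A. Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. STOC 2017. arXiv:1704.00807.
- **[HS18]** B. Haeupler, A. Shahrasbi. Synchronization strings: explicit constructions, local decoding, and applications. STOC 2018. arXiv:1710.09795.
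- **[HSV18]** B. Haeupler, A. Shahrasbi, E. Vitercik. Synchronization strings: channel simulations and interactive coding for insertions and deletions. ICALP 2018. arXiv:1707.04233.
- **[KR13]** G. Kol, R. Raz. Interactive channel capacity. STOC 2013.
- **[Lov66]** L. Lovász. On decomposition of graphs. *Studia Sci. Math. Hungar.*, 1966.
- **[Man94]** U. Manber. Finding similar files in a large file system. USENIX Winter 1994.
- **[New91]** I. Newman. Private vs. common random bits in communication complexity. *Inf. Process. Lett.*, 1991.
- **[Sch96]** L. J. Schulman. Coding for interactive communication. *IEEE Trans. Inf. Theory*, 1996.
- **[SW19]** A. A. Sherstov, P. Wu. Optimal interactive coding for insertions, deletions, and substitutions. *IEEE Trans. Inf. Theory*, 2019.
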